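# Summation theorems of Sato–Shintani type for pairs of $n$-ary quadratic forms and graded Lie algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that smoothed sums of the class numbers of pairs of $n$-ary quadratic forms are finite sums of half-integral powers of the height, with logarithmic factors, up to an error smaller than every power. The associated zeta functions therefore continue to the plane with finitely many poles, although the space is not prehomogeneous for $n\ge4$. For odd $n\ge5$ we compute the secondary term, which is positive. We prove a similar expansion for Vinberg representations of semisimple groups, with exponents read off from nilpotent orbits. The method replaces the usual analysis of the cusp by two linear recurrences, found at two different primes.

## 1. Introduction

### 1.1. Results on $2\times n\times n$ boxes

Fix $n\ge3$. A *box* is a pair $x=(A,B)$ of symmetric $n\times n$ matrices, and its *resolvent* is the binary form
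$$f_x=\det(T_1A+T_2B).$$
For an integral form $f$ with $\operatorname{disc}f\ne0$, let $h(f)$ count the $\mathrm{SL}_n(\mathbb Z)$-classes of integral boxes with resolvent $f$, each with weight $1/|\mathrm{Stab}|$. Let $\varphi$ be a smooth function on the real binary $n$-ic forms, with compact support in $\{\operatorname{disc}\neq0\}$.

**Theorem 1.1.** *There are polynomials $P_0,\dots,P_{n-1}$, depending on $\varphi$, such that for every $K$ and all $X\geq1$,*
$$\sum_f h(f)\,\varphi(f/X)=\sum_{j=0}^{n-1}X^{\,n+1-j/2}P_j(\log X)+O_K(X^{-K}).$$
*If $\psi$ is a smooth function on the unit sphere, supported in $\{\operatorname{disc}\ne0\}$, then $\sum_f h(f)\psi(f/|f|)|f|^{-s}$ continues meromorphically to $\mathbb C$. Its poles lie among*
$$n+1,\quad n+\tfrac12,\quad n,\quad\dots,\quad\tfrac{n+3}2 .$$
*The same holds if the boxes are subject to finitely many congruence conditions.*

**Theorem 1.2.** *Let $n\ge5$ be odd, and put $Z_n=\zeta(2)\cdots\zeta(n)$. Then, for some $C$,*
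$$\sum_f h(f)\,\varphi(f/X)=c_0X^{n+1}+c_1X^{n+1/2}+O(X^n\log^CX),$$
*where*
$$c_0=Z_n\int\bigl(1+2^{r_1+r_2-1}\bigr)\varphi(f)\,df,\qquad c_1=Z_n\,\frac{\zeta(n/2)}{2\zeta(n)}\sum_{\ell\in\mathbb P^1(\mathbb Q)}\int\frac{\varphi(f)\,df}{|f(\ell)|^{1/2}}.$$
*Here $f$ has $r_1$ real roots and $r_2$ complex pairs, and $\ell$ is written with coprime integer coordinates.*

So the class numbers are biased upward, most strongly where $f$ takes a small value.

These are the class numbers of O'Dorney's memoir [O], which proves a reflection theorem for them when $n=3$ and conjectures one for all odd $n$. They count self-balanced ideals, a form of $2$-torsion, in rings of rank $n$. The prototype of the reflection theorem was discovered in the coefficients of Shintani's zeta functions [Sh], so one may ask whether the rest of Shintani's theory also extends to every $n$.

The general theory of Sato and Shintani [SS] needs a dense orbit, which $\mathrm{GL}_2\times\mathrm{GL}_n$ has on boxes only for $n\le3$. For $n=3$, the poles of the series ordered by discriminant are the subject of Yukie's book [Y1]. For odd $n$, the two parts of $c_0$ correspond to the irreducible orbits counted by Ho, Shankar and Varma [HSV] and the reducible orbits counted by Swaminathan [Sw]. We know of no earlier secondary term for $n\geq5$.

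### 1.2. Results on graded Lie algebras

Let $\mathfrak h=\bigoplus_{i\in\mathbb Z/m}\mathfrak h_i$ be a graded semisimple Lie algebra over $\mathbb Q$ with $\mathfrak h_0$ split semisimple. The simply connected group $G$ of $\mathfrak h_0$ acts on $V=\mathfrak h_1$. Many spaces used to average Selmer groups arise in this way.

Let $N=\dim V$, and let $\Gamma\subset G(\mathbb Q)$ be an arithmetic group preserving a coset $L\subset V(\mathbb Q)$ of a lattice. Let $\omega$ be a smooth $G(\mathbb R)$-invariant function on the stable points of $V(\mathbb R)$, with support compact modulo $G(\mathbb R)$.

**Theorem 1.3.** *For every $K$ and all $\lambda\geq1$,*
$$\sum_{x\in\Gamma\backslash L}\frac{\omega(x/\lambda)}{|\Gamma_x|}=\sum_\kappa\lambda^{N-\kappa}P_\kappa(\log\lambda)+O_K(\lambda^{-K}),$$
*with polynomials $P_\kappa$. The exponents $\kappa\in\frac12\mathbb Z\cap[0,N]$ are the numbers*
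$$\kappa=\tfrac12\operatorname{tr}\bigl(\operatorname{ad}H\mid\mathfrak z_{\mathfrak h_0}(y)\bigr),$$
*where $y\in\mathfrak h_{-1}$ is nilpotent with unimodular stabilizer and $H\in\mathfrak h_0$ is the neutral element of an $\mathfrak{sl}_2$-triple through $y$ ($H=0$ if $y=0$). The degree of $P_\kappa$ is less than the number of geometric orbits that give $\kappa$.*

The closest earlier results concern binary quartic forms. Yukie [Y2] continued their zeta integral past its first two poles. Shankar and Taniguchi [ST] obtained the secondary term with a sharp cutoff, and also for $2$-Selmer groups. Theorem 1.3 shows that, for our weights, there is no third term.

### 1.3. Methods

Let $G$ be any connected semisimple group over $\mathbb Q$, and $V$ a representation of dimension $N$. Let $\mathcal N\subset V^*$ be the *null cone*, where all homogeneous invariants of positive degree vanish. Write $\mathfrak g_y$ for the Lie algebra of the stabilizer of $y$.

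**Definition 1.4.** A point $y\in V^*$ is *unimodular* if $\operatorname{tr}(\operatorname{ad}\eta\mid\mathfrak g_y)=0$ for all $\eta\in\mathfrak g_y$. If moreover $\xi y=y$ for some $\xi\in\mathfrak g$, the *weight* of $y$ is
$$\kappa(y)=\operatorname{tr}(\operatorname{ad}\xi\mid\mathfrak g_y),$$
which does not depend on $\xi$. For a finite set $\mathcal K\subset\mathbb Q$, we call $V$ *conical with weights in $\mathcal K$* if for each prime $p$ there is an integer $a\ge1$ such that, for every $y\in\mathcal N(\mathbb Q_p)$:

- (a) some cocharacter $\mu$ of $G$ over $\mathbb Q_p$ satisfies $\mu(z)y=z^ay$;
- (b) if $y$ is unimodular, then $\kappa(y)\in\mathcal K$.

Call $x\in V(k)$ *$k$-stable* if $\lim_{z\to0}\mu(z)x$ exists for no nontrivial cocharacter $\mu$ over $k$. *Stable* means $\bar k$-stable. Call a Schwartz–Bruhat function $\Phi=\prod_v\Phi_v$ on $V(\mathbb A)$ *admissible* if, at some place $v_0$, the factor $\Phi_{v_0}$ vanishes off the $\mathbb Q_{v_0}$-stable points. Let $\lambda>0$ act at the real place, and put
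$$I(\Phi,\lambda)=\int_{G(\mathbb Q)\backslash G(\mathbb A)}\sum_{x\in V(\mathbb Q)}\Phi(\lambda^{-1}\gamma^{-1}x)\,d\gamma,\qquad Z(\Phi,s)=\int_0^\infty I(\Phi,\lambda)\lambda^{-s}\frac{d\lambda}{\lambda}.$$

**Theorem 1.5.** *Let $V$ be conical with weights in $\mathcal K$, and let $\Phi$ be admissible. Then $Z(\Phi,s)$ continues meromorphically to $\mathbb C$, with poles only at the points $N-\kappa$, $\kappa\in\mathcal K$. For every $K$ and all $\lambda\geq1$,*
$$I(\Phi,\lambda)=\sum_{\kappa\in\mathcal K}\lambda^{N-\kappa}P_\kappa(\log\lambda)+O_K(\lambda^{-K}).$$

The idea is that dilating by a power of $p$ at the real place is the same as dilating at $p$. There, a polynomial in the dilation removes the contribution of the null cone to Poisson summation. This gives a linear recurrence for $I$, which confines the poles to vertical arithmetic progressions. A second prime gives incommensurable progressions, so only real poles survive.

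The ingredients have precedents. Homogeneity of nilpotent orbital integrals goes back to Harish-Chandra, and Arthur [A] used local harmonic analysis to describe the unipotent part of the trace formula. Igusa [I] related poles of local zeta functions to singular orbits. Kudla and Rallis [KR] regularized theta integrals by an operator at one place. Section 3 uses Bernstein's localization principle [B].

### 1.4. Limitations and questions

We do not prove the reflection conjecture of [O]. Our weights are smooth, and we do not sieve to maximal orders: that would need a tail estimate saving more than $X^{1/2}$, far beyond [BSW]. We also do not decide which of $P_2,\dots,P_{n-1}$ are nonzero.

The exponents in Theorem 1.1 arise as $(n+1+r+d)/2$, with $d$ odd and $rd\le n$. We suspect that reflection exchanges the terms $(r,d)$ and $(d,r)$ when both are present.

### 1.5. Structure of this work

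Section 2 reduces Theorem 1.5 to a local statement, which Section 3 proves. Section 4 computes the weights and deduces Theorems 1.1 and 1.3. Section 5 proves Theorem 1.2. Appendix A gives examples.

### 1.6. Notation

We write $u_+=\max(u,0)$ and $u_-=(-u)_+$. The letter $K$ is an arbitrarily large constant. Implied constants may depend on $K$ and on the test function. The Fourier transform commutes with $G$, since $G$ acts with determinant $1$.

## 2. Global-to-local reduction

### 2.1. Two estimates

**Lemma 2.1.** *Let $\Phi$ be admissible.*

- *(a) $I(\Phi,\lambda)$ converges absolutely. It is $O(\lambda^K)$ as $\lambda\to0$ and grows at most polynomially as $\lambda\to\infty$.*
- *(b) If $\widehat\Phi_p$ vanishes on $\mathcal N(\mathbb Q_p)$ for some prime $p$, then $I(\Phi,\lambda)=O(\lambda^{-K})$ as $\lambda\to\infty$.*

*Proof.* Let $\Theta(\gamma)$ be the inner sum. The quotient has finite volume, so it suffices to bound $\sup|\Theta|$. By reduction theory we may take $\gamma=t\gamma_0$, where $t$ lies in the identity component of the real points of a maximal $\mathbb Q$-split torus and $\gamma_0$ lies in a fixed compact set. Let $|t|\ge1$ be the larger of the operator norms of $t^{\pm1}$ on $V$.

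Only $\mathbb Q$-stable points $x$ of a fixed lattice contribute to $\Theta$. The torus weights occurring in such an $x$ lie in no closed half-space through the origin. There are finitely many possible sets of weights, and the nonzero weight components of $x$ are bounded below. Hence $\|t^{-1}x\|\gg|t|^c$ for a fixed $c>0$. Also $\|t^{-1}x\|\ge\|x\|/|t|$. Since $\Phi_\infty$ is Schwartz,
$$\Theta(\gamma)\ll(\lambda|t|^{-c})^K(1+\lambda|t|)^N.\tag{2.1}$$
This proves (a).

For (b), Poisson summation gives
$$\Theta(\gamma)=\lambda^N\sum_{y\notin\mathcal N}\widehat\Phi(\lambda\gamma^{-1}y),$$
with $y$ in a fixed lattice. For each such $y$, one of finitely many homogeneous invariants takes a nonzero integer value. Hence $\|t^{-1}y\|\gg1$, and for $\lambda\ge1$,
$$\Theta(\gamma)\ll\lambda^{N-K}|t|^N.\tag{2.2}$$
Use (2.2) when $|t|\le\lambda^{2/c}$, and (2.1) otherwise. ∎

### 2.2. Reducing the expansion to a local theorem

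For functions in $C_c^\infty(V^*(\mathbb Q_p))$, write $\Psi\sim\Psi'$ if the difference is a finite sum $\sum(\gamma_i\Psi_i-\Psi_i)$ with $\gamma_i\in G(\mathbb Q_p)$.

**Theorem 2.2 (local recurrence).** *Let $a$ be as in Definition 1.4, and put $(S\Psi)(y)=\Psi(p^{-a}y)$. There is an integer $\nu$ such that, for every $\Psi$,*
$$\prod_{\kappa\in\mathcal K}(S-p^{-a\kappa})^\nu\,\Psi\sim\Psi'$$
*for some $\Psi'$ vanishing on $\mathcal N(\mathbb Q_p)$.*

*Proof of Theorem 1.5.* Fix a prime $p\ne v_0$. Replace $a$ by a multiple, so that $\prod_{q\ne p,\infty}\Phi_q$ is invariant under multiplication by $p^a$. Define $T\Phi$ by changing $\Phi_p(x)$ to $\Phi_p(p^ax)$. The substitution $x\mapsto p^{-a}x$ in the sum over $V(\mathbb Q)$ gives
$$I(T\Phi,\lambda)=I(\Phi,p^a\lambda),\qquad Z(T\Phi,s)=p^{as}Z(\Phi,s).$$

On $\widehat\Phi_p$, the operator $T$ acts as $p^{aN}S$. Changing the factor at $p$ preserves admissibility, and $I$ is invariant under $G(\mathbb Q_p)$. So Theorem 2.2 gives an admissible $\Phi'$, satisfying the hypothesis of Lemma 2.1(b), with
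$$\prod_{\kappa\in\mathcal K}\bigl(p^{as}-p^{a(N-\kappa)}\bigr)^\nu\,Z(\Phi,s)=Z(\Phi',s).\tag{2.3}$$
The right side is entire. Thus $Z(\Phi,s)$ is meromorphic, with poles in
$$N-\mathcal K+\frac{2\pi i}{a\log p}\,\mathbb Z.$$
Now repeat the argument with a second prime $q\ne v_0$. Since $\log p/\log q$ is irrational, all poles are real.

The operator $\lambda\,d/d\lambda$ acts on $I$ through the Euler operator on $\Phi'_\infty$. This preserves the hypotheses of Lemma 2.1, because the non-stable points form a cone. So $Z(\Phi',s)$ decays rapidly in vertical strips.

The product in (2.3) is periodic. In any vertical strip it is bounded below outside small discs around its zeros. By the maximum principle in those discs, $Z(\Phi,s)$ also decays rapidly as $|\operatorname{Im}s|\to\infty$. Mellin inversion and a shift of contour give the expansion. ∎

### 2.3. From integrals to class numbers

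Suppose $G$ is split and simply connected, and let $\Gamma,L,\omega$ be as in §1.2. The group $G(\mathbb R)$ acts properly on the stable points. Choose a smooth $\beta\ge0$, compactly supported in the stable points, that is positive somewhere on each orbit in $\operatorname{supp}\omega$. Put
$$\Phi_\infty(x)=\frac{\omega(x)\beta(x)}{\int_{G(\mathbb R)}\beta(\gamma^{-1}x)\,d\gamma},$$
extended by zero. Then $\int\Phi_\infty(\gamma^{-1}x)\,d\gamma=\omega(x)$, and unfolding gives
$$\sum_{x\in\Gamma\backslash L}\frac{\omega(x/\lambda)}{|\Gamma_x|}=\int_{\Gamma\backslash G(\mathbb R)}\sum_{x\in L}\Phi_\infty(\lambda^{-1}\gamma^{-1}x)\,d\gamma.\tag{2.4}$$
Changing $\Gamma$ to a commensurable group multiplies (2.4) by a constant. By strong approximation, (2.4) is therefore a constant multiple of $I(\Phi,\lambda)$, where the finite part of $\Phi$ is the indicator of the closure of $L$.

## 3. The local recurrence

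*Proof of Theorem 2.2.* Put $F=\mathbb Q_p$ and $R=\prod_{\kappa\in\mathcal K}(S-p^{-a\kappa})$. By Definition 1.4(a), multiplication by $p^a$ preserves every $G(F)$-orbit in $\mathcal N(F)$.

*One orbit.* Let $O=G(F)y$. The space of $G(F)$-coinvariants of $C_c^\infty(O)$ is dual to the space of invariant distributions on $O$.

If $y$ is not unimodular, then $\det\operatorname{Ad}$ is a nontrivial $F$-character of $G_y^\circ$, so it is unbounded on $G_y(F)$. Then $O$ has no invariant distribution, and the coinvariants vanish.

If $y$ is unimodular, integration identifies the coinvariants with $\mathbb C$. Put $m=\mu(p)$. Conjugation by $m$ normalizes $G_y$ and has determinant $p^{a\kappa(y)}$ on $\mathfrak g_y$. Its determinant on $\mathfrak g/\mathfrak g_y$ thus has $p$-adic absolute value $p^{a\kappa(y)}$. Therefore
$$\int_O S\Psi=\int\Psi(\gamma m^{-1}y)\,d\gamma=\int\Psi(m\gamma m^{-1}y)\,d\gamma=p^{-a\kappa(y)}\int_O\Psi .$$
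In both cases $R$ kills the coinvariants of $C_c^\infty(O)$.

*A family of orbits.* By Rosenlicht's theorem [Ro] and Noetherian induction, there are closed $G$-stable subvarieties
$$\mathcal N=\mathcal N_0\supset\mathcal N_1\supset\dots\supset\mathcal N_\nu=\varnothing$$
such that each $Y=\mathcal N_i\smallsetminus\mathcal N_{i+1}$ has a geometric quotient $\pi:Y\to Y/G$. Let $\Psi\in C_c^\infty(Y(F))$ and $b\in(Y/G)(F)$.

The fibre over $b$ is closed in $Y(F)$, and each $G(F)$-orbit in it is open in it. By the first step, $R\Psi$ agrees on this fibre with a sum $\sum(\gamma_j\psi_j-\psi_j)$. We may extend the $\psi_j$ to elements of $C_c^\infty(Y(F))$. The difference of the two sides has compact support missing the fibre. So they agree over a neighbourhood of $b$.

Cover $\pi(\operatorname{supp}R\Psi)$ by finitely many disjoint compact open sets, each inside such a neighbourhood. The indicator functions of their preimages are $G(F)$-invariant. Multiplying the corresponding identities by these functions and adding, we find that $R$ kills the coinvariants of $C_c^\infty(Y(F))$.

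*Conclusion.* Suppose $\Psi\in C_c^\infty(V^*(F))$ vanishes on $\mathcal N_{i+1}(F)$. Its restriction to $Y(F)$ then has compact support. Apply the second step, and extend the resulting functions first by zero to $\mathcal N_i(F)$ and then to $V^*(F)$. This shows that $R\Psi$ is equivalent to a function vanishing on $\mathcal N_i(F)$. Since $R$ preserves equivalence, $\nu$ such steps prove the theorem. ∎

## 4. Weights of null orbits

### 4.1. Singular pencils

The dual of the space of boxes is the same space, twisted by an automorphism of $\mathrm{SL}_n$. So we may treat $y\in\mathcal N$ as a pair $(A,B)$ of symmetric forms on $E=F^n$ whose resolvent vanishes identically.

By Kronecker's classification [W], $y$ is an orthogonal sum
$$y=y_0\perp L_{e_1}\perp\dots\perp L_{e_r},\qquad r\ge1,$$
where $y_0$ has size $k\geq0$ and nonzero resolvent. The block $L_e$ lives on $P\oplus Q$, with bases $p_0,\dots,p_e$ and $q_1,\dots,q_e$. Its only nonzero pairings are
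$$A(p_j,q_j)=B(p_{j-1},q_j)=1.$$

**Proposition 4.1.** *Condition (a) of Definition 1.4 holds with $a=2\cdot n!$. If $y$ is unimodular, then all its singular blocks have the same size $d=2e+1$, and*
$$\kappa(y)=\tfrac n2\,(n+1-r-d).$$

*Proof.* Let $\mathfrak z\subset\mathfrak{gl}(E)$ be the annihilator of $y$. For $t\in F^r$, let $\eta_t\in\mathfrak z$ act by $t_i$ on $P_i$, by $-t_i$ on $Q_i$, and by $0$ on the regular block. Its trace is $\sum t_i$. The identity matrix acts on forms by $-2$. Hence
$$\xi=\frac{n\,\eta_{(1,\dots,1)}-r}{2r}$$
is traceless and satisfies $\xi y=y$. Since $2r\xi$ is diagonal with integer entries, (a) follows.

To compute $\mathfrak z$, view $y$ as a Kronecker module $E\rightrightarrows E^*$. It is the sum of a regular module $\mathcal R$ and the modules
$$\mathcal P_i=(Q_i\rightrightarrows P_i^*),\qquad\mathcal I_i=(P_i\rightrightarrows Q_i^*).$$
There are no nonzero maps $\mathcal I_i\to\mathcal P_j$, $\mathcal I_i\to\mathcal R$ or $\mathcal R\to\mathcal P_j$. The standard dimensions [Ri, §3.2] and the weights of $\eta_t$ are:

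| Space | Dimension | Weight |
|---|---|---|
| $\operatorname{Hom}(\mathcal P_i,\mathcal P_j)$ | $(e_j-e_i+1)_+$ | $t_i-t_j$ |
| $\operatorname{Hom}(\mathcal P_i,\mathcal I_j)$ | $e_i+e_j$ | $t_i+t_j$ |
| $\operatorname{Hom}(\mathcal P_i,\mathcal R)$ | $k$ | $t_i$ |

Transposition is an anti-involution of the endomorphism algebra which exchanges $\mathcal P_i$ and $\mathcal I_i$. Its $(-1)$-eigenspace is $\mathfrak z$.

This eigenspace meets $\operatorname{Hom}(\mathcal P_i,\mathcal I_i)$ trivially. Indeed, a map $q_j\mapsto\sum_lc_{lj}p_l$ annihilates $L_e$ only if
$$c_{lj}=-c_{jl},\qquad c_{l-1,j}=-c_{j-1,l}\qquad(1\le j,l\le e).$$
These relations make $c$ constant on antidiagonals. Each antidiagonal contains an entry $c_{jj}$ or $c_{j-1,j}$, and those entries vanish.

Apart from a summand of weight zero, $\mathfrak z$ therefore consists of the first row of the table for all $i,j$, the second for $i<j$, and the third for all $i$. Using $(1+m)_+-(1-m)_+=m+\operatorname{sgn}m$ for integers $m$, we obtain
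$$\operatorname{tr}(\operatorname{ad}\eta_t\mid\mathfrak z)=\sum_iw_it_i,\qquad w_i=k+\sum_{j\ne i}\bigl(2e_j+\operatorname{sgn}(e_j-e_i)\bigr).$$
The trace on $\mathfrak g_y=\mathfrak z\cap\mathfrak{sl}(E)$ is the same.

Unimodularity requires this trace to vanish when $\sum t_i=0$, so all the $w_i$ are equal. But $e_i<e_j$ implies $w_i>w_j$. Hence all the $e_i$ are equal, and
$$w_i=(n-rd)+(r-1)(d-1)=n+1-r-d.$$
Finally, $\kappa(y)=\frac n{2r}\sum w_i$. ∎

*Proof of Theorem 1.1.* If $\operatorname{disc}f\ne0$, the boxes with resolvent $f$ form one closed geometric orbit with finite stabilizer, so they are stable. The real orbits have representatives built from the real factors of $f$ and finitely many signs. Hence $\omega(x)=\varphi(f_x)$ has compact support modulo $\mathrm{SL}_n(\mathbb R)$.

Apply §2.3 and Theorem 1.5, with $N=n(n+1)$ and $X=\lambda^n$. Since $rd\le n$, the integer $j=n+1-r-d$ lies in $[0,n-1]$, and $\lambda^{N-\kappa}=X^{n+1-j/2}$.

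For the Dirichlet series, take $\varphi(f)=\psi(f/|f|)\chi(|f|)$ with $\chi\in C_c^\infty(\mathbb R_{>0})$. The Mellin transform in $X$ is the series times $\int\chi(t)t^{s-1}dt$. We can choose $\chi$ to make this factor nonzero at any given $s$. ∎

### 4.2. Finitely many null orbits

**Proposition 4.2.** *If $\mathcal N$ has finitely many geometric orbits, then $V$ is conical. The degree of $P_\kappa$ is less than the number of unimodular orbits of weight $\kappa$.*

*Proof.* The connected group $\mathbb G_m$ permutes the orbits, so it preserves each. Thus, for $y\in\mathcal N(F)$, the group $\{(\gamma,z):\gamma y=zy\}$ maps onto $\mathbb G_m$. Some $F$-cocharacter of this group has nontrivial image, which gives $\mu(z)y=z^ay$ with $a\geq1$. There are finitely many $G(F)$-orbits [BS], so one $a$ serves for all.

In Section 3 we may take each stratum $Y$ to be a Galois conjugacy class of orbits. It then needs one linear factor of $R$ if it is unimodular, and none otherwise. The bound on pole orders follows as in (2.3). ∎

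*Proof of Theorem 1.3.* The Killing form identifies $V^*$ with $\mathfrak h_{-1}$. By Vinberg [V], the null cone consists of the nilpotent elements and has finitely many orbits. Each nonzero nilpotent $y$ lies in a graded $\mathfrak{sl}_2$-triple. Taking $\xi=H/2$ gives the stated weight. It lies in $\frac12\mathbb Z_{\ge0}$, because the centralizer of $y$ is spanned by highest weight vectors.

The element $H$ has trace zero on $\mathfrak h_0$ and on $\mathfrak h_{-1}$. The space $[y,\mathfrak h_0]$ has a complement in $\mathfrak h_{-1}$ spanned by lowest weight vectors. Hence
$$0\le\operatorname{tr}(H\mid[y,\mathfrak h_0])=2\dim Gy-2\kappa,$$
so $\kappa\le N$. Now apply Proposition 4.2, §2.3 and Theorem 1.5. ∎

## 5. The first two coefficients

Let $n=2g+1\ge5$, and let $\Phi$ now denote the function $\Phi_\infty$ of §2.3 for $\omega(x)=\varphi(f_x)$. Normalize $d\gamma$ by an integral basis of $\mathfrak{sl}_n$, so that the space of unimodular lattices $\Lambda\subset\mathbb R^n$ has volume $Z_n$. Our sum is
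$$\int\Theta(\Lambda)\,d\Lambda,\qquad\Theta(\Lambda)=\sum_{x\text{ integral on }\Lambda}\Phi(x/\lambda).$$
Call a quantity *negligible* if it is $o(\lambda^{N-n/2})$. By Theorem 1.1, it suffices to prove Theorem 1.2 with a negligible error.

### 5.1. Real orbits

A real box with $\operatorname{disc}f\ne0$ is an orthogonal sum of $r_1$ blocks of size one and $r_2$ indefinite blocks of size two. Its orbit is determined by $f$ and one sign for each real root, the product of the signs being prescribed. So there are $2^{r_1-1}$ orbits over $f$, each with stabilizer of order $2^{r_1+r_2-1}$.

We claim that $dx=2^{n-1}d\gamma\,df$. Up to sign this is an identity of algebraic volume forms, so we may check it at a diagonal box $(a_i,b_i)$. Put $\theta_i=b_i/a_i$, $a_0=\prod a_i$ and $\mathcal V=\prod_{i<j}(\theta_i-\theta_j)$.

- The off-diagonal directions of the group contribute $a_0^{n-1}\mathcal V$.
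- The diagonal entries have volume form $2^{n-1}a_0\,d^\times t\,da_0\,d\theta$, where $d^\times t$ is the form on the torus.
- The resolvent has $df=a_0^n\mathcal V\,da_0\,d\theta$.

This proves the claim. Consequently, for an invariant function $J$,
$$\int\Phi(x)J(x)\,dx=\int2^{r_2}\varphi(f)\sum_{\text{orbits }x\text{ over }f}J(x)\,df.\tag{5.1}$$

### 5.2. Three zones

Write the successive minima of $\Lambda$ as $t_i=\lambda^{u_i-1/2}$, with $u_1\le\dots\le u_n$. Then $\sum u_i=n/2+O(1/\log\lambda)$. A *cell* is a set of lattices whose minima lie in given dyadic ranges. By reduction theory, it has measure $O(\prod_{i<j}t_i/t_j)$. In a reduced basis $w_1,\dots,w_n$, the entries $x(w_i,w_j)$ of a box counted by $\Theta$ are integers of size $O(\lambda^{u_i+u_j})$.

So a cell contributes $O(\lambda^{N+E(u)})$, where
$$E(u)=2\sum_{i\le j}(u_i+u_j)_+-\sum_{i<j}|u_i-u_j|-2(n+1)\sum_iu_i.$$
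For $\rho>0$, put
$$\alpha(\rho)=\#\{i:u_i>\rho\},\qquad\beta(\rho)=\#\{i:u_i<-\rho\},\qquad D=\alpha-\beta.$$

**Lemma 5.1.**

- *(a) We have $\sum u_i=\int_0^\infty D\,d\rho$ and $E(u)=-\int_0^\infty\bigl(D(n-D)-2\beta\bigr)d\rho$.*
- *(b) If $D\ge1$, then $D(n-D)-2\beta\ge\frac43D$, unless $(\alpha,\beta)$ is $(n,0)$, $(n-1,0)$ or $(g+1,g)$.*
- *(c) If the cell contributes, then $D(\rho)\ge1$ for $\rho<\max|u_i|$, outside a set of measure $O(1/\log\lambda)$.*

*Proof.* (a) Put $s_i(\rho)=\operatorname{sgn}(u_i)\mathbf 1_{|u_i|>\rho}$. Use the identities $2u_+=u+|u|$ and
$$|u_i+u_j|-|u_i-u_j|=2\int s_is_j\,d\rho,\qquad\sum s_i=D,\qquad\sum s_i^2=D+2\beta.$$

(b) We must bound $c=n-D-2\beta/D$, given $2\beta\le n-D$. Exclude the three listed pairs. If $\beta=0$, or if $D=1$, then $c\ge2$. If $D=2$, then $2\beta\le n-3$, so $c\ge(n-1)/2\ge2$. If $D\ge3$ and $\beta\ge1$, then $c\ge2\beta(1-1/D)\ge4/3$.

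(c) Suppose $\beta\ge\max(\alpha,1)$ at some $\rho$ whose distance from every $|u_i|$ exceeds a large multiple of $1/\log\lambda$. Then all entries with $i\le\beta$ and $j\le n-\alpha$ vanish. If $2\beta>n$, the resolvent is zero. Otherwise it is divisible by the square of a $\beta\times\beta$ determinant. In both cases $\operatorname{disc}f_x=0$. ∎

Fix a small $\varepsilon>0$, and divide the lattices into three zones.

- The *body* is defined by $u_1+u_2\ge\varepsilon$.
- The *cusp* consists of the $\Lambda$ with a primitive sublattice $\Lambda_0$ of rank $g$ whose minima are at most $\lambda^{-1/2-\varepsilon}$, while those of $\Lambda/\Lambda_0$ are at least $\lambda^{-1/2+\varepsilon}$. Such a $\Lambda_0$ is unique. As $g\geq2$, the cusp misses the body.
- The *middle zone* is the rest.

In the middle zone, $u_1+u_2<\varepsilon$ and $\min(-u_g,u_{g+1})<2\varepsilon$. The first two exceptional pairs in (b) require $-u_1\le\rho<u_2$, and the third requires $\rho<2\varepsilon$. So they occur on a set of measure $O(\varepsilon)$, and
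$$E(u)\le-\tfrac43\cdot\tfrac n2+O(\varepsilon).$$
By (a) and (c), $u$ is bounded, so only $O(\log^n\lambda)$ cells contribute. The middle zone is therefore negligible.

### 5.3. The body

The lattice dual to the integral boxes consists of the sums $\sum_{i\le j}y_{ij}\otimes w_iw_j$ with $y_{ij}\in\mathbb Z^2$. In the body, $u$ is bounded and $u_i+u_j\ge\varepsilon$ unless $i=j=1$. Poisson summation thus gives
$$\Theta(\Lambda)=\lambda^N\bigl(\widehat\Phi(0)+W(\Lambda)\bigr)+O(\lambda^{-K}),$$
where
$$W(\Lambda)=\frac12\sum_{w\in\Lambda\text{ primitive}}\ \sum_{0\ne\ell\in\mathbb Z^2}\widehat\Phi(\lambda\,\ell\otimes w^2).$$
Here the terms with $w\ne\pm w_1$ are absorbed by the error.

We claim that the integral of $1+|W|$ outside the body is negligible. Put $\sigma=\sum(u_i)_-$. The sum over $\ell$ is
$$O\bigl((\lambda|w|^2)^{-2}(1+\lambda|w|^2)^{-n}\bigr).$$
The vectors $\pm w_1$ therefore contribute $O(\lambda^{4(u_1)_-})$, and the others $O(\lambda^{4(u_2)_-+\sigma})$. So $W\ll\lambda^{4\sigma}$.

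For each $k$, keeping only the factors with $i\le k<j$ shows that a cell has measure $O(\lambda^{-n\sum_{i\le k}(1/2-u_i)})$. There are two cases.

- If $\sigma\ge\varepsilon$, take $k$ to be the number of negative $u_i$. The cell contributes $O(\lambda^{-n/2-(n-4)\sigma})$.
- If $\sigma<\varepsilon$, take $k=2$. A cell outside the body contributes $O(\lambda^{-n+(n+4)\varepsilon})$.

Summing over cells and multiplying by $\lambda^N$ gives a negligible total, as claimed.

By Siegel's mean value theorem, the body now contributes, up to a negligible error,
$$Z_n\lambda^N\widehat\Phi(0)+\frac{Z_n\lambda^{N-n/2}}{2\zeta(n)}\sum_{\ell\ne0}\int_{\mathbb R^n}\widehat\Phi(\ell\otimes w^2)\,dw.\tag{5.2}$$
The sum converges absolutely, since its terms are $O(|\ell|^{-n/2})$. By (5.1),
$$\widehat\Phi(0)=\int2^{r_1+r_2-1}\varphi\,df.$$

Write $x_\ell=\ell_1A+\ell_2B$. After averaging over $\pm\ell$, Fresnel's formula turns the integral in (5.2) into
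$$2^{-n/2}\int\Phi(x)\cos\Bigl(\frac\pi4\operatorname{sig}x_\ell\Bigr)|f_x(\ell)|^{-1/2}dx.$$
To justify this, insert a Gaussian in $w$ and use dominated convergence. The function $|f_x(\ell)|^{-1/2}$ is integrable on $\operatorname{supp}\Phi$ by §5.1.

As $x$ runs over the orbits above $f$, the signature of $x_\ell$ runs over the sums of $r_1$ signs with a prescribed product. Over all choices of signs, the cosines add up to $2^{r_1/2}$. Since $r_1$ is odd, negating the signs changes their product and preserves the cosine. So our sum of cosines is $2^{r_1/2-1}$.

By (5.1), the last display equals $\frac12\int\varphi(f)|f(\ell)|^{-1/2}df$. Each point of $\mathbb P^1(\mathbb Q)$ occurs in the sum over $\ell$ with total factor $2\zeta(n/2)$. Hence the second term of (5.2) is $c_1X^{n+1/2}$.

### 5.4. The cusp

In the cusp, every box counted vanishes on $\Lambda_0$. In an adapted basis it has the shape
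$$x=\begin{pmatrix}0&M\\ M^{\mathsf T}&S\end{pmatrix},$$
where $M$ is a pair of $g\times(g+1)$ matrices. For any pair $(\Lambda,\Lambda_0)$ with $\Lambda_0$ primitive of rank $g$, define
$$\Theta^\flat(\Lambda,\Lambda_0)=\sum_{M\text{ integral}}\int_{S\text{ real}}\Phi(x/\lambda)\,dS.$$

Define $u_1\leq\dots\leq u_g$ by the minima of $\Lambda_0$, and $u_{g+1}\leq\dots\leq u_n$ by those of $\Lambda/\Lambda_0$. A cell of pairs contributes $O(\lambda^{N+E^\flat(u)})$ to $\int|\Theta^\flat|$, where
$$E^\flat(u)=2\sum_{i\le g<j}(u_i+u_j)_++2\sum_{g<i\le j}(u_i+u_j)-\sum_{i<j}(u_j-u_i)-2(n+1)\sum_iu_i.$$

Form $u'$ by subtracting a large $\tau$ from the first $g$ coordinates and adding $\tau$ to the others. Then $E^\flat(u)=E^\flat(u')=E(u')$. The ranges of the entries of $M$ do not change, so the proof of Lemma 5.1(c) applies to $u'$.

Put $\delta=\min(-u_g,u_{g+1})$. The only exceptional pair that occurs for $u'$ is $(g+1,g)$, and it occurs exactly for $\rho<\delta+\tau$. Also $\int D=n/2+\tau$. Hence, up to $O(1/\log\lambda)$,
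$$E^\flat(u)\le-\tfrac43\bigl(\tfrac n2-\delta\bigr),\qquad\delta\le|u_i'|-\tau\le\tfrac n2.$$
So $\Theta^\flat$ is integrable over all pairs, and the pairs with $\delta<\varepsilon$ are negligible.

The pairs with $\delta\ge\varepsilon$ make up the cusp. There, Poisson summation in $S$ replaces $\Theta$ by $\Theta^\flat$ with error $O(\lambda^{-K})$. It remains to prove the following.

**Lemma 5.2.** $\displaystyle\int\Theta^\flat=Z_nX^{n+1}\int\varphi\,df.$

The invariant $Q$ and the castling transform used below also appear in [BSW]. Reducible orbits are counted in [Sw].

*Proof.* The resolvent is $\pm m^{\mathsf T}Sm$, where $m$ is the vector of signed maximal minors of the pencil $M$. If its discriminant is nonzero, then $M$ has rank $g$ everywhere on $\mathbb P^1$. So $M=\gamma_1M_0\gamma_2$ over $\mathbb Q$, where $M_0$ has rows $T_2e_i-T_1e_{i+1}$ for $0\le i<g$. The only automorphisms of $M_0$ are scalars. The determinant $Q(M)$ of the coefficient matrix of $m$ satisfies
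$$|Q(M)|=|\det\gamma_1|^{g+1}|\det\gamma_2|^g.$$

Unfolding gives
$$\int\Theta^\flat=\sum_M\int\varphi(f_x/X)\,dS.$$
Here $M$ runs over $\mathrm{GL}_g(\mathbb Z)\times\mathrm{GL}_{g+1}(\mathbb Z)$-classes with $Q\ne0$. The variable $S$ runs modulo the translations $U^{\mathsf T}M+M^{\mathsf T}U$, with $U$ integral. No stabilizer factor appears, since $-1\notin\mathrm{SL}_n$.

Take $M=M_0$. The translations identify $T_2e_ie_j$ with $T_1e_{i+1}e_j$, and so move any off-diagonal entry step by step onto the diagonal. Comparing ranks, they map isomorphically onto the lattice of off-diagonal entries. For diagonal $S$, the $n+1$ entries are the coefficients of $\pm f_x$. So the integral is $X^{n+1}\int\varphi$.

For general $M$, changing variables in $S$, $f$ and $U$ multiplies this by
$$|\det\gamma_2|^{2g+4}\cdot|\det\gamma_1\det\gamma_2|^{-2(n+1)}\cdot|\det\gamma_1|^{g+1}|\det\gamma_2|^{-g}=|Q(M)|^{-3}.$$
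We must therefore evaluate $z_g=\sum_M|Q(M)|^{-3}$.

View $M$ as a map $\mathbb Z^{2g}\to\mathbb Z^{g+1}$. Up to $\mathrm{GL}_{g+1}(\mathbb Z)$, it is given by its kernel $C$, which is primitive of rank $g-1$, and an overlattice of $\mathbb Z^{2g}/C$. A pencil of size $(g-1)\times g$ is likewise given by such a $C$ and a sublattice of $C$. In both cases, index $k$ multiplies $|Q|$ by $k^g$.

At index $1$ the two values of $|Q|$ agree. Indeed, both are $\mathrm{GL}_g$-relative invariants of degree $g$ in the Plücker coordinates of $C$. This group has an open orbit, and both values are $1$ at $M_0$. Counting overlattices and sublattices gives
$$\frac{z_g}{\prod_{i=0}^g\zeta(3g-i)}=\frac{z_{g-1}}{\prod_{i=0}^{g-2}\zeta(3g-i)},\qquad z_0=1.$$
Thus $z_g=z_{g-1}\zeta(2g)\zeta(2g+1)$, and $z_g=Z_n$. ∎

Adding the three zones gives $c_0X^{n+1}+c_1X^{n+1/2}+o(X^{n+1/2})$. In Theorem 1.1 we must therefore have $P_0=c_0$ and $P_1=c_1$. This proves Theorem 1.2. ∎

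## Appendix A. Examples of weights

The following lists come directly from Definition 1.4.

| Space | Unimodular null orbits, with weights | Possible powers |
|---|---|---|
| Binary cubics | zero: $0$; double root: $0$; triple root: $2/3$ | $\lambda^4,\ \lambda^{10/3}$ |
| Binary quartics | zero: $0$; triple root: $0$; quadruple root: $1/2$ | $\lambda^5,\ \lambda^{9/2}$ |
| Ternary cubics | zero: $0$; cuspidal: $0$; conic and tangent: $1$; triple line: $1$; three concurrent lines: $2$ | $\lambda^{10},\ \lambda^9,\ \lambda^8$ |

With $X=\lambda^4$, the first row gives Shintani's exponents $1$ and $5/6$. With $X=\lambda^6$, the second gives the exponents $5/6$ and $3/4$ of [Y2] and [ST].

Finally, let $\mathrm{SO}_n$ act on traceless self-adjoint operators, and let $y$ have Jordan blocks of sizes $\pi_1\ge\pi_2\ge\cdots$. The powers of $y$ are self-adjoint. So $\mathfrak g_y$ consists of one copy of the intertwiners between each pair of blocks $i<j$. These have $H$-weights $\pi_i+\pi_j-2-2l$, for $0\le l<\pi_j$. Hence
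$$\kappa=\frac12\sum_{i<j}\pi_j(\pi_i-1).$$
This is half the number of pairs of cells of the Young diagram that share neither a row nor a column. It is unchanged by transposing the diagram, and its least positive value is $(n-2)/2$.
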